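\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dist}{\mathsf d}

\begin{document}
\title[Inviscid limit for large BV data]
{The inviscid limit of the one--dimensional isothermal Navier--Stokes equations\\ for large BV data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the one--dimensional isothermal Navier--Stokes equations converge, as the viscosity tends to zero, to the BV entropy solution of the Euler equations. The total variation of the data and the length of the time interval are arbitrary, and the whole family converges. The limit is also stable: an initial perturbation with relative entropy $\mathcal E_0$, of any size, produces at time $T$ a relative entropy of order at most $\mathcal E_0+\sqrt{T\mathcal E_0}$, and the square root is optimal. Earlier results of this kind for general BV data require small total variation. The main new tool is a weighted relative entropy estimate for shocks of any strength. In it the usual rigid shift is replaced by a monotone weight that solves a variational problem at each time. A minimization over wave--front patterns then extends the estimate from one shock to general BV solutions.
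\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
In the Lagrangian mass coordinate, a viscous isothermal gas is governed by
\begin{equation}
\begin{cases}
v_t-u_x=0,\\
u_t+p(v)_x=\mu\left(\dfrac{u_x}{v}\right)_x,
\end{cases}
\qquad p(v)=\frac1v,\qquad x\in\R,\quad t>0,
\label{NS}
\end{equation}
together with
\begin{equation}
(v,u)(x,0)=(v_0^\mu,u_0^\mu)(x)\longrightarrow U_\pm=(v_\pm,u_\pm)\quad\text{as }x\to\pm\infty .
\label{data}
\end{equation}
The unknowns are the specific volume $v>0$ and the velocity $u$. The viscosity $\mu\in(0,1]$ is a constant, and $v_\pm>0$. Setting $\mu=0$ gives the isothermal Euler equations
\begin{equation}
v_t-u_x=0,\qquad u_t+p(v)_x=0 .
\label{Euler}
\end{equation}
Nishida \cite{Ni} showed in 1968 that \eqref{Euler} has a global entropy solution for all BV data away from vacuum, however large. We ask whether this solution is the limit of \eqref{NS} as $\mu\to0$, and we prove that it is.

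\medskip

{\bf Background of study.} The link between viscous and inviscid shocks goes back to Gilbarg \cite{Gi}. Stability of viscous shock profiles under small perturbations was proved by Matsumura and Nishihara \cite{MN}, and for general amplitudes by means of an effective velocity in \cite{VY,HH}. Zhao, Li, Li, Liu and Mei \cite{ZLLLM}, whose paper is the starting point of this one, recently treated profiles with an end state of infinite density, for pressures that stay finite there. Zhang and Zhao \cite{ZZ} allow large perturbations of sufficiently weak shocks. The inviscid limit for large data needs more than either result. Shocks are strong, they interact, and on the viscous scale their perturbations are not small.

The inviscid limit is known for several special wave patterns, such as non--interacting shocks \cite{HL,GX,GMWZ} and the interaction of two shocks \cite{LWW}. For large data and $p=v^{-\gamma}$ with $\gamma>1$, Chen and Perepelitsa \cite{CP} obtained convergence of a subsequence to a finite--energy weak solution. That method gives neither BV regularity nor uniqueness of the limit. For general BV data there are two principal results, and both assume small total variation. Bianchini and Bressan \cite{BB} treated hyperbolic systems with artificial viscosity. Chen, Kang and Vasseur \cite{CKV} treated the barotropic Navier--Stokes equations.

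The work \cite{CKV} rests on the relative entropy method \cite{Da,Di} with shifts and weights \cite{Le,KV0}. Its building block is the contraction estimate of Kang and Vasseur for weak viscous shocks \cite{KV1,KV2}; see \cite{EEKO} for the isothermal gas. Smallness of the shock matters here. Blochas and Cheng \cite{BC} showed that, for the viscosity law of \cite{KV1}, contraction with a rigid shift and a weight of the same type fails for strong shocks.

At the inviscid level, Chen, Krupa and Vasseur \cite{CKrV} combined shifts and weights with front tracking, and Chen, Faile and Krupa \cite{CFK} used the $L^1$ theory to make the stability quantitative. Cheng \cite{Ch} extended weak--BV stability to large BV solutions of isothermal gas dynamics. These results concern bounded weak solutions with strong traces, a class to which limits of \eqref{NS} are not known a priori to belong.

\medskip

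{\bf Main difficulty and strategy.} We have no $L^\infty$ or BV bound on the viscous solutions that is uniform in $\mu$, so we use only the relative entropy. An estimate for one shock has to be restarted after every interaction, and therefore it must not lose any constant factor. For a strong shock such an estimate is the central difficulty.

We obtain it by not comparing the solution with a translate of the viscous profile. Let $E(X,t)$ be the weighted relative entropy with respect to the \emph{inviscid} shock placed at $X$. We average $E$ against a probability measure in $X$, add a convex penalty on that measure, and minimize. The distribution function of the optimal measure acts as a monotone weight whose shape adapts to the solution. For a suitable penalty, the Euler--Lagrange equation turns all terms without a sign into the elementary inequality $z(1+\lambda-\log z)\le e^\lambda$. A shift depending on space was used earlier, for multidimensional scalar equations, in \cite{KVW}.

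For many waves we borrow two ideas from the inviscid theory. One is a weight that decreases at interactions \cite{CKrV,Ch}. The other is to pay for the shifts with an $L^1$ stability estimate \cite{CFK}. Instead of running a front tracking algorithm along the viscous flow, we minimize over a fixed class of wave--front patterns and show that the minimum can only grow slowly. This requires following the fronts only for a short time, during which they do not meet.

\medskip

\noindent\textbf{Notation.}
We write $\sigma^\pm=\max\{\pm\sigma,0\}$. A \emph{state} is a pair $U=(\tilde v,\tilde u)$ with $\tilde v>0$. Labels carry over to components, so that $U_l=(v_l,u_l)$ and $p_l=1/v_l$. For a function $U$ of $x$ we set $\TV(U)=\TV(\log\tilde v)+\TV(\tilde u)$. The step function equal to $U_\pm$ for $\pm x>0$ is denoted by $U_\infty$, and $(\hat v,\hat u)$ is a fixed smooth function with $\hat v>0$ that equals $U_\infty$ for $|x|\ge1$. Integrals without limits are over $x\in\R$.

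\medskip

{\bf Inviscid solutions.} Let
\[
\mathcal D=\{U:\ \TV(U)<\infty,\ U-U_\infty\in L^1(\R)\}.
\]
We use the following known result. Existence and the bound on the variation are due to Nishida \cite{Ni}, and the Lipschitz semigroup to Colombo and Risebro \cite{CR}. Since waves have bounded speed, the case $U_-\ne U_+$ reduces to the case $U_-=U_+$ by changing the data far away.

\begin{theorem}[\cite{Ni,CR}]\label{thm:SRS}
There is a semigroup $S_t:\mathcal D\to\mathcal D$, $t\ge0$, whose trajectories are entropy solutions of \eqref{Euler}, with the following properties.
\begin{enumerate}
\item For each $M$ there is $C_M$ such that, if $\TV(U),\TV(U')\le M$ and $t,t'\ge0$, then
\[
\TV(S_tU)\le C_M,\qquad
\|S_tU-S_{t'}U'\|_{L^1}\le C_M\big(\|U-U'\|_{L^1}+|t-t'|\big).
\]
\item If $U$ is a step function with finitely many jumps, then for small $t$ the function $S_tU$ is obtained by piecing together the Lax solutions of the Riemann problems at the jumps.
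\end{enumerate}
\end{theorem}

{\bf Viscous solutions.} As in \cite{Ka,BD,VY,ZLLLM}, we use the effective velocity
\begin{equation}
b=u-\mu\frac{v_x}{v}=u+\mu\frac{p_x}{p},\qquad\text{which satisfies}\qquad b_t+p_x=0 .
\label{b}
\end{equation}
Here and below $p=1/v$. The relative entropy of $W=(v,b)$ with respect to $U=(\tilde v,\tilde u)$ is
\begin{equation}
\eta(W|U)=\frac12(b-\tilde u)^2+\frac{v}{\tilde v}-1-\log\frac v{\tilde v}.
\label{eta}
\end{equation}
For each $\mu$ we assume, with no uniformity in $\mu$, that
\begin{equation}
v_0^\mu-\hat v\in H^2(\R),\qquad u_0^\mu-\hat u\in H^1(\R),\qquad \inf v_0^\mu>0 .
\label{reg}
\end{equation}

\begin{proposition}[Global existence]\label{prop:exist}
Under \eqref{reg}, the problem \eqref{NS}--\eqref{data} has a unique global solution with
\[
(v-\hat v,u-\hat u)\in C([0,\infty);H^1),\qquad u_x\in L^2_{\rm loc}([0,\infty);H^1),
\]
such that $1/v$ is bounded on bounded time intervals. The function $b$ is continuous in $(x,t)$.
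\end{proposition}

This is classical. We denote the solution by $(v^\mu,u^\mu)$ and put $W^\mu=(v^\mu,b^\mu)$.

\medskip

{\bf Stability and the inviscid limit.} Our main result is the following.

\begin{theorem}[Stability of large BV solutions]\label{thm:stab}
Let $M>0$ be arbitrary, let $\bar U_0\in\mathcal D$ with $\TV(\bar U_0)\le M$, and set $\bar U(t)=(\bar v,\bar u)(t)=S_t\bar U_0$. Suppose that the data satisfy \eqref{reg} and
\[
\mathcal E_0:=\limsup_{\mu\to0}\int\eta(W^\mu(0)|\bar U_0)\dd x<\infty .
\]
Then, for every $T>0$,
\begin{equation}
\limsup_{\mu\to0}\ \sup_{0\le t\le T}\int\eta(W^\mu(t)|\bar U(t))\dd x
\le C\Big(\mathcal E_0+\sqrt{T\mathcal E_0}\Big),
\label{main}
\end{equation}
where $C$ depends only on $M$ and $U_\pm$.
\end{theorem}

\begin{theorem}[Inviscid limit]\label{thm:limit}
Let $\bar U_0\in\mathcal D$ be arbitrary and $(\bar v,\bar u)(t)=S_t\bar U_0$. Suppose that \eqref{reg} holds and
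\begin{equation}
\int\Big\{\eta\big((v_0^\mu,u_0^\mu)\big|\bar U_0\big)+\mu^2|\partial_x\log v_0^\mu|^2\Big\}\dd x\to0
\quad\text{as }\mu\to0 .
\label{prep}
\end{equation}
Then, for every $T>0$, the whole family converges:
\begin{gather*}
v^\mu\to\bar v\ \text{ in }L^\infty(0,T;L^1_{\rm loc}),\qquad
u^\mu\to\bar u\ \text{ in }L^2(0,T;L^1_{\rm loc}),\\
b^\mu-\bar u\to0\ \text{ in }L^\infty(0,T;L^2).
\end{gather*}
Conditions \eqref{reg} and \eqref{prep} hold, in particular, for the mollification of $\bar U_0$ at scale $\mu$.
\end{theorem}

\begin{remark}
The term $\sqrt{T\mathcal E_0}$ cannot be improved. Let $\bar U_0$ be a $2$--shock at the origin. On $[-RT,0]$, with $R$ a large constant, move its left state a small distance $\varepsilon$ along the shock curve of the right state, and mollify at scale $\mu$. Then $\mathcal E_0$ is of order $\varepsilon^2T$. Up to time $T$ the shock speed is changed by an amount of order $\varepsilon$. By Theorem \ref{thm:limit}, the left side of \eqref{main} is at least of order $\varepsilon T$.
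\end{remark}

\begin{remark}
The proof gives no rate in $\mu$ and no BV bound on the viscous solutions. It uses the isothermal law in Theorem \ref{thm:SRS} and in Lemmas \ref{lem:interact} and \ref{lem:shock}. We make no claim for $p=v^{-\gamma}$ with $\gamma>1$, or for the pressures of \cite{ZLLLM}.
\end{remark}

Section~\ref{sec:fronts} constructs the wave--front patterns and their weights. Section~\ref{sec:stab} contains the viscous estimates and the proofs of Theorems \ref{thm:stab} and \ref{thm:limit}. Appendix~\ref{app} proves Proposition \ref{prop:exist} and compares $u$ with $b$.

\section{Wave fronts and weights}\label{sec:fronts}
From now on $M$ and $\bar U$ are as in Theorem \ref{thm:stab}, and $C$ denotes constants depending only on $M$ and $U_\pm$. Put
\[
g(\sigma)=2\sinh(\sigma^+/2)-\sigma^+,\qquad \varphi(\sigma)=\sigma+g(\sigma).
\]
The function $g$ is convex and nondecreasing, and it vanishes on $(-\infty,0]$. Hence it is superadditive on $[0,\infty)$.

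For $i\in\{1,2\}$, an \emph{$i$--front of strength} $\sigma\ne0$ is a pair of states $U_l,U_r$ with
\begin{equation}
\log\frac{v_r}{v_l}=(-1)^i\sigma,\qquad u_r-u_l=-\varphi(\sigma).
\label{front}
\end{equation}
Its \emph{speed} is $s=(p_r-p_l)/(u_r-u_l)$. If $\sigma>0$, the front is a Lax shock and $s=(-1)^i\sqrt{p_lp_r}$ is the shock speed. If $\sigma<0$, its states bound a centered $i$--rarefaction wave, and $s$ lies strictly between the edge speeds $(-1)^ip_l$ and $(-1)^ip_r$.

The Riemann problem with any two states $U_l,U_r$ is solved by a $1$--wave and a $2$--wave whose strengths $\alpha,\beta$ form the unique solution of
\begin{equation}
\beta-\alpha=\log(v_r/v_l),\qquad \varphi(\alpha)+\varphi(\beta)=u_l-u_r .
\label{RP}
\end{equation}
Using the first equation when $\alpha\beta\le0$ and the second otherwise, we get
\begin{equation}
|\alpha|+|\beta|\le|\log(v_r/v_l)|+|u_r-u_l| .
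\label{RPbound}
\end{equation}

Fix $\delta\in(0,1]$. The \emph{resolution} of the jump from $U_l$ to $U_r$ is the following list of fronts. Take the $1$--wave and then the $2$--wave, omit a wave of strength zero, and split a rarefaction of strength $\sigma$ into $\lceil|\sigma|/\delta\rceil$ equal fronts. The state between the two waves is the \emph{middle state}.

A \emph{pattern} $\psi$ consists of states $U_0=U_-,U_1,\dots,U_N=U_+$ and points $x_1\le\dots\le x_N$ such that each pair $U_{n-1},U_n$ is an $i_n$--front of strength $\sigma_n\ge-\delta$. We also write $\psi$ for the step function equal to $U_n$ on $(x_n,x_{n+1})$, where $x_0=-\infty$ and $x_{N+1}=+\infty$. With $K=\cosh(M/2)$, set
\[
\mathcal V(\psi)=\sum_n|\sigma_n|,\qquad \Upsilon(\psi)=K\mathcal V(\psi)+\sum_n\sigma_n^+ .
\]
Given a number $N_*$, we work in the class
\begin{equation}
\mathcal P=\Big\{\psi:\ \mathcal V(\psi)\le M,\quad N(\psi)+\frac2\delta\Upsilon(\psi)\le N_*\Big\}.
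\label{class}
\end{equation}
Every $\psi\in\mathcal P$ has $\TV(\psi)\le M+\varphi(M)$. All its states, and all values of $\bar U$, lie in a compact set $\mathcal K\subset(0,\infty)\times\R$ that depends only on $M$ and $U_\pm$.

To the state $U_n$ we attach the weight
\begin{equation}
a_n=\exp\Big(K\mathcal V(\psi)+\sum_{m\le n,\ i_m=2}\sigma_m^++\sum_{m>n,\ i_m=1}\sigma_m^+\Big),
\label{weight}
\end{equation}
and $a_\psi$ denotes the corresponding step function. Then $1\le a_\psi\le C$ on $\mathcal P$. Neither the numbers $a_n$ nor membership in $\mathcal P$ depend on the points $x_n$. Across an $i$--front of strength $\sigma$, from left to right,
\begin{equation}
\log a\ \text{ jumps by }\ (-1)^i\sigma^+,\qquad \log(a/\tilde v)\ \text{ jumps by }\ (-1)^i\sigma^- .
\label{jumps}
\end{equation}

That $\mathcal V$ does not increase at interactions is a form of Nishida's estimate; see \cite{Ni,PRV}. We need the following refinement.

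\begin{lemma}\label{lem:interact}
Let $\psi\in\mathcal P$. Form a pattern $\psi'$, with weights $a'$, by replacing a block of consecutive fronts with the resolution of the jump between the two end states of the block. Then $\psi'\in\mathcal P$, and the following hold.
\begin{enumerate}
\item The weights of the end states and of the states outside the block do not increase.
\item The new middle state $U_{\rm mid}$ satisfies $a'_{\rm mid}\le a_n$ and $a'_{\rm mid}/v_{\rm mid}\le a_n/v_n$ for every state $U_n$ of the old block.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the block contain $n_1$ fronts of the first family, with strengths $\alpha_m$, and $n_2$ of the second, with strengths $\beta_m$. Put $A=\sum\alpha_m$ and $A_+=\sum\alpha_m^+$, and define $B,B_+$ likewise. By \eqref{RP}, the outgoing strengths are $\alpha=A+\xi$ and $\beta=B+\xi$, where
\begin{equation}
2\xi+g(\alpha)+g(\beta)=\sum g(\alpha_m)+\sum g(\beta_m)\le g(A_+)+g(B_+).
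\label{xi}
\end{equation}
Equality holds if each family contains at most one shock. Set
\[
D_1=A_+-\alpha^+,\qquad D_2=B_+-\beta^+,\qquad \Delta=\mathcal V(\psi)-\mathcal V(\psi').
\]
Then $D_1,D_2\ge-\xi^+$. The identity $|\sigma|=2\sigma^+-\sigma$ gives $\Delta=2(D_1+D_2+\xi)$. We claim that
\begin{equation}
K\Delta\ge\xi^+,\qquad \Upsilon(\psi)-\Upsilon(\psi')=K\Delta+D_1+D_2\ge\xi^- .
\label{drop}
\end{equation}
If $\xi<0$, then \eqref{xi} shows that an outgoing wave is a shock, say $\beta>0$. Thus $D_2\ge|\xi|$ and $D_1\ge0$, which gives \eqref{drop}. If $\xi,D_1,D_2\ge0$, the claim is clear. In the remaining case $\xi>0$ and, say, $D_1<0$. Then \eqref{xi} gives $2\xi\le g(B_+)-g(\beta)$. Hence $D_2>0$ and $2\xi\le g'(M)D_2\le KD_2$. Since $\Delta\ge2D_2$ and $D_1\ge-\xi$, we again obtain \eqref{drop}.

Next let $n_1',n_2'$ be the numbers of outgoing fronts. We show that
\begin{equation}
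n_1'+n_2'\le n_1+n_2+2\xi^-/\delta .
\label{count}
\end{equation}
If $\xi=0$, or if $\xi>0$ and $n_1,n_2\ge1$, then $n_i'\le n_i$. Suppose that $\xi>0$ and, say, $n_1=0$. Then $n_2\ge2$, and by \eqref{xi} the block contains a shock. So $n_1'=1$ and $n_2'\le n_2-1$. If $\xi<0$, the inequality in \eqref{xi} is strict. One family, say the second, therefore contains two shocks. With $m=\lceil|\xi|/\delta\rceil\ge1$ we get $n_1'\le n_1+m$ and $n_2'\le n_2-2+m$. This proves \eqref{count}. By \eqref{drop} and \eqref{count}, $\psi'\in\mathcal P$.

To the left of the block, $\log a$ decreases by $K\Delta+D_1$. To the right it decreases by $K\Delta+D_2$. Both numbers are nonnegative, which proves (1).

No outgoing front contributes to the two sums in \eqref{weight} for $U_{\rm mid}$. As $\Delta\ge0$, this gives $a'_{\rm mid}\le a_n$. Finally, let $U_l$ be the left end state. By \eqref{jumps} and \eqref{drop},
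\begin{align*}
\log\frac{a'_{\rm mid}}{v_{\rm mid}}
&=\log\frac{a_l}{v_l}-K\Delta-D_1-\alpha^-
=\log\frac{a_l}{v_l}-(A_+-A)+\xi-K\Delta\\
&\le\log\frac{a_l}{v_l}-\sum\alpha_m^-\le\log\frac{a_n}{v_n}.\qedhere
\end{align*}
\end{proof}

We measure distances with the metric
\[
\dist(U,U')=\sup_{t\ge0}\|S_tU-S_tU'\|_{L^1},
\]
for which each $S_t$ is nonexpansive. On $\mathcal P\cup\{\bar U_0\}$ and the trajectories issuing from this set, Theorem \ref{thm:SRS} gives
\begin{equation}
\|U-U'\|_{L^1}\le\dist(U,U')\le C\|U-U'\|_{L^1}.
\label{metric}
\end{equation}
The next lemma is the usual error estimate of front tracking \cite{Br}.

\begin{lemma}\label{lem:track}
Let $\psi(\tau)\in\mathcal P$, $0\le\tau\le\tau_0$, be obtained by moving each front of $\psi(0)$ with its own speed. Suppose that the fronts occupy distinct points for $\tau>0$. Then $\dist(\psi(\tau),S_\tau\psi(0))\le C\delta\tau$.
\end{lemma}

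\begin{proof}
Let $0<\tau<\tau_0$ and let $\vartheta>0$ be small. By Theorem \ref{thm:SRS}, the functions $S_\vartheta\psi(\tau)$ and $\psi(\tau+\vartheta)$ differ only in the rarefaction fans. Hence
\[
\dist\big(\psi(\tau+\vartheta),S_\vartheta\psi(\tau)\big)\le C\vartheta\sum(\sigma_n^-)^2\le C\delta\vartheta .
\]
The Lipschitz function $\tau\mapsto\dist(\psi(\tau),S_\tau\psi(0))$ thus has upper right derivative at most $C\delta$.
\end{proof}

\section{Nonlinear stability in the inviscid limit}\label{sec:stab}
\subsection{The relative entropy functional and the main estimate}
We omit the superscript $\mu$ when no confusion can arise. For a constant state $U$, \eqref{NS} and \eqref{b} give
\begin{equation}
\partial_t\eta(W|U)+\partial_xq(U)=-\mu\frac{p_x^2}{p},\qquad q(U):=(p-\tilde p)(u-\tilde u).
\label{entropy}
\end{equation}
The following inequalities hold for all $W\in(0,\infty)\times\R$ and $U,U'\in\mathcal K$:
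\begin{gather}
\eta(W|U')\le C\eta(W|U)+C|U-U'|^2,
\label{triangle}\\
b^2+|\log v|\le C\big(1+\eta(W|U)\big),\qquad |b|+(\log v)^+\le C\big(1+\sqrt{\eta(W|U)}\big).
\label{growth}
\end{gather}
Indeed, the volume part of \eqref{eta} is comparable to $(v-\tilde v)^2$ on a large compact subinterval of $(0,\infty)$, and to $v+|\log v|$ outside it.

For $0<\varepsilon\le1$, define
\begin{equation}
\mathcal J(\psi,t)=\int a_\psi\,\eta(W^\mu(t)|\psi)\dd x,\qquad
\mathcal E^\mu(t)=\inf_{\psi\in\mathcal P}\Big\{\mathcal J(\psi,t)+\varepsilon\,\dist(\psi,\bar U(t))\Big\}.
\label{functional}
\end{equation}
For fixed $\mu$ and bounded $t$, the norm $\|W_t\|_{L^2}$ and the functions $v,1/v$ are bounded. Thus $|\partial_t\mathcal J|\le C_\mu(1+\mathcal J)$ uniformly in $\psi$. Since $\bar U$ is Lipschitz in time for $\dist$, the function $\mathcal E^\mu$ is continuous.

\begin{proposition}[Main estimate]\label{prop:main}
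There are $C_0>0$ and $\varepsilon_0\in(0,1]$, depending only on $M$ and $U_\pm$, with the following property. Fix $\delta$, $N_*$ and $0<\varepsilon\le\varepsilon_0$ such that $\mathcal P\neq\emptyset$, and put $\Gamma=C_0(\varepsilon^2+\delta)$. Then, for every $T>0$,
\begin{equation}
\limsup_{\mu\to0}\ \sup_{0\le t\le T}\big(\mathcal E^\mu(t)-2\Gamma t\big)\le\limsup_{\mu\to0}\mathcal E^\mu(0).
\label{mainest}
\end{equation}
\end{proposition}

The proof rests on two estimates in a \emph{cell} $[0,h]$, where $0<h\le1$. Let $s_*$ be the largest pressure of a state in $\mathcal K$; it bounds the speed of every front. In the next two subsections we consider a time interval $[0,t_1]$ such that
\begin{equation}
t_1\le\frac h{4s_*},\qquad
\int_0^h\eta(W(t)|U)\dd x\le H\quad\text{for }0\le t\le t_1,\ U\in\mathcal K .
\label{cell}
\end{equation}
We write $C_*$ for constants that may also depend on $h$ and $H$, and we assume $\mu\le1/C_*$. The reflection $(x,u,b)\mapsto(-x,-u,-b)$ exchanges the two families, so it suffices to treat $2$--waves.

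\subsection{Weighted estimates for shocks}
We begin by constructing the penalty. Let $0<\sigma\le M$ and set
\[
y_l=e^{-\sigma/2},\qquad y_r=e^{\sigma/2},\qquad f(z)=\frac{z^2}2-\log z-1,\qquad
k=\frac1{y_r-y_l}\int_{y_l}^{y_r}f(1/z)\dd z .
\]
Note that $y_ly_r=1$, $y_r-y_l=\varphi(\sigma)$ and $|k|\le C$. For $y_l\le y\le y_r$ and $r\ge0$, define
\begin{align}
\Theta(y,r)&=\max_{1\le j\le y_r}\Big\{-jr-\int_y^{y_r}\big(f(j/z)-k\big)\dd z\Big\},
\label{Theta}\\
L(y,r)&=r\log r+\int_1^\infty\big(\Theta(y,\zeta r)+\zeta r\big)\frac{\mathrm d\zeta}{\zeta^2}.
\label{L}
\end{align}

\begin{lemma}\label{lem:L}
The functions $\Theta$ and $L$ have the following properties.
\begin{enumerate}
\item $\Theta+r$ is bounded by $C$, is $C$--Lipschitz, and is convex and nonincreasing in $r$. For $y<y_r$ the maximizer $j=j(y,r)$ in \eqref{Theta} is unique, and $\Theta$ is $C^1$ with
\begin{equation}
\Theta_r=-j,\qquad \Theta_y=f(j/y)-k .
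\label{dTheta}
\end{equation}
\item $L$ is convex in $r$. The function $L-r\log r$ is continuous, bounded by $C$, and $C$--Lipschitz in $y$. Moreover, for $\zeta>0$,
\begin{equation}
\frac{\mathrm d}{\mathrm d\zeta}\big[\zeta L(y,r/\zeta)\big]=\Theta(y,r/\zeta),\qquad
L(y_r,0)=0,\qquad L(y,r)\ge-C\sqrt r .
\label{Lprop}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Theta+r$ is a maximum of uniformly Lipschitz functions that are affine in $r$ with slope $1-j\le0$. The choice $j=1$ bounds it from below. Since $f$ is strictly convex, the maximizer is unique for $y<y_r$, and therefore continuous. This gives (1).

The first assertions of (2) follow from (1) and \eqref{L}. For $r>0$ we have
\[
\frac{L(y,r)}r=\log r+\int_r^\infty\frac{\Theta(y,z)+z}{z^2}\dd z,
\]
so $L-rL_r=\Theta$. Also $L(y,0)=\Theta(y,0)$. This proves the two identities in \eqref{Lprop}.

For $r=0$, the $j$--derivative of the expression in braces in \eqref{Theta} is $(y_r-y)\big(1/j-j/(yy_r)\big)$. Hence $j(y,0)=\sqrt{yy_r}$, and
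\[
\Theta_y(y,0)=f\big(\sqrt{y_r/y}\big)-k .
\]
As $f$ increases on $[1,\infty)$, the function $\Theta(\cdot,0)$ is concave. It vanishes at $y_r$. It also vanishes at $y_l$, because $j(y_l,0)=1$. Thus $\Theta(\cdot,0)\ge0$. By (1),
\[
\Theta(y,r)+r\ge-C\min\{r,1\}\ge-C\sqrt r .
\]
Inserting this in \eqref{L} and using $r\log r\ge-\sqrt r$ gives the last inequality in \eqref{Lprop}.
\end{proof}

\begin{lemma}[Shocks of any strength]\label{lem:shock}
Assume \eqref{cell}. Let $U_l,U_r\in\mathcal K$ form a $2$--front of strength $\sigma\in(0,M]$ and speed $s$, and let $0\le\kappa\le1$. Define
\begin{align*}
E(X,t)&=y_l\int_0^X\eta(W|U_l)\dd x+y_r\int_X^h\eta(W|U_r)\dd x,\\
E_*(t)&=\min_{0\le X\le h}\big\{E(X,t)+\kappa\varphi(\sigma)|X-st|\big\},\\
\mathcal B(t)&=y_l\,q(U_l)\big|_{x=0}-y_r\,q(U_r)\big|_{x=h}.
\end{align*}
There is a Lipschitz function $F\ge E_*$ on $[0,t_1]$ such that
\begin{gather}
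F(0)\le\max_{0\le X\le\mu}E(X,0)+C_*\sqrt\mu,
\label{F0}\\
F'\le\mathcal B+C\sigma\kappa^2+C_*(F-E_*)+\mu\qquad\text{a.e. in }[0,t_1].
\label{Fprime}
\end{gather}
The constants do not depend on $\sigma$.
\end{lemma}

\begin{proof}
\emph{Step 1: normalization.} We have $sv_l=y_l$, $sv_r=y_r$ and $u_l-u_r=1/y_l-1/y_r$. After adding a bounded constant to all velocities, we may assume that $u_l=1/y_l$ and $u_r=1/y_r$. Put
\[
w=\frac{b^2}2+\log\frac ps .
\]
For $i\in\{l,r\}$, expanding the definitions gives
\begin{align*}
y_i\eta(W|U_i)&=y_iw-b+sv+\frac1{2y_i}+y_i\log y_i-y_i,\\
y_iq(U_i)&=y_ipu-p-su+\frac s{y_i}.
\end{align*}
Since $\int_{y_l}^{y_r}(z^{-2}-1)\dd z=0$, these formulas and \eqref{entropy} yield
\begin{align}
E_X&=-\varphi(\sigma)(w+k),
\label{EX}\\
E_t&=\mathcal B+\varphi(\sigma)(pu-s)\big|_{x=X}
-\mu y_l\int_0^X\frac{p_x^2}p\dd x-\mu y_r\int_X^h\frac{p_x^2}p\dd x .
\label{Et}
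\end{align}

\emph{Step 2: the variational problem.} Let $\Phi(z)=\kappa|z|+\Lambda z^2$, where $\Lambda\ge1$ will be fixed in Step 5. Call a function $y$ \emph{admissible} if it is absolutely continuous and nondecreasing on $[0,h]$, with $y(0)=y_l$ and $y(h)=y_r$. For such $y$, set $r=\mu y_x/y\ge0$ and
\begin{equation}
\mathcal F(y,t)=\int_0^h\Big[\frac{E(x,t)}{\varphi(\sigma)}+\Phi(x-st)\Big]y_x\dd x+\int_0^hL(y,r)\dd x .
\label{calF}
\end{equation}
Here $y_x\dd x/\varphi(\sigma)$ is a probability measure, and $\int_0^hr\dd x=\mu\sigma$.

A minimizer exists for each $t$. Indeed, along a minimizing sequence $\int_0^h r\log r$ is bounded. On a subsequence, $r$ converges weakly in $L^1$ and $y$ converges uniformly. The first integral in \eqref{calF} then converges, and the second is lower semicontinuous by Lemma \ref{lem:L}.

By \eqref{Lprop} and the Cauchy--Schwarz inequality, $\int_0^hL(y,r)\dd x\ge-C\sqrt\mu$. With this constant $C$, define
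\[
F(t)=\min_y\mathcal F(y,t)+C\sqrt\mu .
\]
Every minimizer then satisfies
\begin{equation}
F(t)\ge E_*(t)+\Lambda\int_0^h(x-st)^2y_x\dd x .
\label{lower}
\end{equation}
Now test $\mathcal F(\cdot,0)$ with the function for which $\log y$ is affine on $[0,\mu]$ and $y=y_r$ on $[\mu,h]$. It has $r=\sigma$ on $[0,\mu]$, and it gives \eqref{F0}.

For fixed $y$, the function $\mathcal F(y,\cdot)$ is differentiable, and its derivative is bounded independently of $y$. Hence $F$ is Lipschitz. Fix an interior time $t$ at which $F$ is differentiable, and a minimizer $y$ for that time. The function $\mathcal F(y,\cdot)-F$ has a minimum at $t$, so $F'(t)=\partial_t\mathcal F(y,t)$. Write $\lambda=\Phi'(x-st)$. By \eqref{Et} and Fubini's theorem,
\begin{equation}
F'(t)=\mathcal B+\int_0^h\Big[(pu-s-s\lambda)y_x-\mu y\frac{p_x^2}p\Big]\dd x .
\label{dF}
\end{equation}

\emph{Step 3: the Euler--Lagrange equation.} Let $\chi\in C_c^\infty(0,h)$. For small $\vartheta$, define an admissible function by $y^\vartheta(x+\vartheta\chi(x))=y(x)$. Changing variables, we find
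\begin{align*}
\mathcal F(y^\vartheta,t)={}&\int_0^h\Big[\frac{E(x+\vartheta\chi,t)}{\varphi(\sigma)}+\Phi(x+\vartheta\chi-st)\Big]y_x\dd x\\
&+\int_0^h(1+\vartheta\chi')\,L\Big(y,\frac r{1+\vartheta\chi'}\Big)\dd x .
\end{align*}
Since $w$ is continuous and $|\Theta|\le C+r$, we may differentiate under the integrals at $\vartheta=0$. By \eqref{Lprop} and \eqref{EX},
\begin{equation}
\partial_x\big[\Theta(y,r)\big]=(\lambda-w-k)y_x\qquad\text{in }\mathcal D'(0,h).
\label{EL0}
\end{equation}
Thus $\Theta(y,r)$ is absolutely continuous on $[0,h]$. So is $r$, because Lemma \ref{lem:L}(1) gives
\[
|r-r'|\le|\Theta(y,r)-\Theta(y',r')|+C|y-y'| .
\]
Let $[0,h')$ be the interval on which $y<y_r$. There \eqref{dTheta} and \eqref{EL0} give
\begin{equation}
j\,r_x=\big(w+f(j/y)-\lambda\big)y_x,\qquad y_x=\frac{yr}\mu .
\label{EL}
\end{equation}
In particular, $|r_x|$ is bounded by a constant times $r$. Since $r\not\equiv0$, it follows that $r>0$ on $[0,h']$. This forces $h'=h$, so \eqref{EL} holds on the whole cell.

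\emph{Step 4: the cancellation.} Put $P=yp$, so that $\mu p_x/p=\mu P_x/P-r$. Using $u=b-\mu p_x/p$, we obtain
\begin{equation}
pu\,y_x-\mu y\frac{p_x^2}p=pb\,y_x-\mu P_x\frac{p_x}p
=pb\,y_x-Pr_x+(rP)_x-\mu\frac{P_x^2}P .
\label{split}
\end{equation}
Let $z=P/(sj)>0$. By \eqref{EL} and the definitions of $w$ and $f$,
\begin{align}
pb\,y_x-Pr_x
&=\frac Pj\Big[\frac{jb}y-\frac{b^2}2-\log\frac ps-\frac{j^2}{2y^2}+\log\frac jy+1+\lambda\Big]y_x\notag\\
&=sz\Big[1+\lambda-\log z-\frac12\Big(b-\frac jy\Big)^2\Big]y_x
\ \le\ se^\lambda y_x .
\label{key}
\end{align}
The last step uses $\max_{z>0}z(1+\lambda-\log z)=e^\lambda$. We insert \eqref{split} and \eqref{key} in \eqref{dF} and drop the term $-r(0)P(0)\le0$. The result is
\begin{equation}
F'\le\mathcal B+s\int_0^h(e^\lambda-1-\lambda)y_x\dd x+r(h)P(h)-\mu\int_0^h\frac{P_x^2}P\dd x .
\label{dF2}
\end{equation}

\emph{Step 5: the remaining terms.} Since $st\le h/4$, we have $\lambda\ge\Lambda h/2$ on $[h/2,h]$. Also $e^{-M}\le y/j\le e^M$. Choose $x_0\in[h/2,3h/4]$ with $r(x_0)\le4\mu\sigma/h$. By \eqref{EL}, \eqref{growth} and \eqref{cell},
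\[
\mu\log\frac{r(h)}{r(x_0)}=\int_{x_0}^h\frac yj\big(w+f(j/y)-\lambda\big)\dd x
\le C(1+H)-\frac18e^{-M}\Lambda h^2 .
\]
Fix $\Lambda\le C_*$ so that the right side is at most $-1$. Then $r(h)\le C_*\mu e^{-1/\mu}$. By \eqref{growth} and \eqref{cell} we also have $\min P\le C_*$. Integrating $(\sqrt P)_x$ from a minimum point gives
\[
P(h)\le C_*+\frac12\int_0^h\frac{P_x^2}P\dd x .
\]
For $\mu\le1/C_*$, the last two terms of \eqref{dF2} therefore add up to at most $\mu$.

Finally, $|\lambda|\le\kappa+2\Lambda|x-st|$. The function $e^\lambda-1-\lambda$ is convex and does not decrease when $\lambda$ is replaced by $|\lambda|$. Hence
\[
e^\lambda-1-\lambda\le\tfrac12\big(e^{2\kappa}-1-2\kappa\big)+C_*(x-st)^2\le3\kappa^2+C_*(x-st)^2 .
\]
Together with \eqref{lower} and $\varphi(\sigma)\le C\sigma$, this turns \eqref{dF2} into \eqref{Fprime}.
\end{proof}

\begin{remark}
The inequality \eqref{key} is sharp. For the exact viscous shock profile on $\R$, the choice $y=sv$ gives $b=1/y$, $P=s$ and $r=y_l+y_r-y-1/y$. Then $j=1$, equation \eqref{EL} holds with $\lambda=0$, and \eqref{key} is an equality. The values $j>1$ in \eqref{Theta} serve to make $\Theta(\cdot,0)\ge0$. This is what gives $F\ge E_*$ with no loss of a constant factor.
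\end{remark}

\subsection{Estimates for rarefaction fronts}
\begin{lemma}\label{lem:rare}
Assume \eqref{cell}. Let $U_0,\dots,U_n\in\mathcal K$ be joined by $2$--fronts with strengths in $[-\delta,0)$, total strength $\sigma\ge-M$, and speeds $s_1<\dots<s_n$. For $0\le X\le\mu^{1/4}$, let $E(X,t)$ be the integral over $[0,h]$ of the relative entropy of $W$ with respect to the step function with these states and with jumps at $X+s_mt$. There is a Lipschitz function $F$ on $[0,t_1]$ such that
\begin{gather*}
\min_XE(X,t)\le F(t)\le\max_XE(X,t),\\
F'\le q(U_0)\big|_{x=0}-q(U_n)\big|_{x=h}+C\delta|\sigma|+C_*\sqrt\mu .
\end{gather*}
\end{lemma}

\begin{proof}
Consider one front $U_l,U_r$, with speed $s$, and put $d=u_r-u_l\in(0,\delta]$. Then $\log(v_r/v_l)=-d$ and $p_r-p_l=sd$. A direct computation gives
\begin{align*}
&q(U_r)-q(U_l)-s\big[\eta(W|U_r)-\eta(W|U_l)\big]\\
&\qquad=d\Big(\frac{p_l+p_r}2+s-p-s^2v\Big)-sd(u-b)\\
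&\qquad\le d\Big(\frac{p_l+p_r}2-s\Big)-\mu sd(\log v)_x
\ \le\ Cd^2-\mu sd(\log v)_x .
\end{align*}
Here we used $p+s^2v\ge2s$ and $p_l<s<p_r$. Summing over the fronts and using \eqref{entropy}, we get
\[
E_t\le q(U_0)\big|_{x=0}-q(U_n)\big|_{x=h}+C\delta|\sigma|
-\mu\sum_ms_md_m(\log v)_x(X+s_mt,t).
\]
Choose a probability density $\theta\in C_c^\infty(0,\mu^{1/4})$ with $|\theta'|\le C\mu^{-1/2}$, and set
\[
F(t)=\int\theta(X)E(X,t)\dd X .
\]
We integrate by parts in $X$. By \eqref{growth} and \eqref{cell}, the last sum contributes at most $C\sqrt\mu\int_0^h|\log v|\dd x\le C_*\sqrt\mu$ to $F'$.
\end{proof}

\subsection{Stability and convergence}
\begin{proof}[Proof of Proposition \ref{prop:main}]
The constants $C_0$ and $\varepsilon_0$ are determined in Step 4. Suppose that \eqref{mainest} fails. By continuity of $\mathcal E^\mu$, there are numbers $\ell<\ell'$, a sequence $\mu\to0$, and times $0\le t_\mu<t'_\mu\le T$ with the following property. The function $\mathcal E^\mu(t)-2\Gamma t$ equals $\ell$ at $t_\mu$, equals $\ell'$ at $t'_\mu$, and stays in $[\ell,\ell']$ in between. In particular,
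\begin{equation}
\mathcal E^\mu(t_\mu+\tau)\ge\mathcal E^\mu(t_\mu)+2\Gamma\tau\qquad\text{for }0\le\tau\le t'_\mu-t_\mu .
\label{contra}
\end{equation}
On these time intervals $\mathcal E^\mu$ is uniformly bounded. By \eqref{triangle}, the integral bound in \eqref{cell} holds there on every interval of length at most one, with $H$ independent of $\mu$. Below, $o(1)$ denotes quantities that tend to zero with $\mu$, uniformly in $\tau$.

\emph{Step 1: resolving the interactions.} Choose $\psi_\mu\in\mathcal P$ such that
\begin{equation}
\mathcal J(\psi_\mu,t_\mu)+\varepsilon\,\dist(\psi_\mu,\bar U(t_\mu))\le\mathcal E^\mu(t_\mu)+\mu .
\label{nearmin}
\end{equation}
It has at most $N_*$ fronts. Along a subsequence, their number is constant and each distance between consecutive fronts has a limit in $[0,\infty]$. Group into blocks the fronts whose distances tend to zero. Each block spans an interval $[x^-,x^+]$ of length $o(1)$. There is $h\in(0,1]$, independent of $\mu$, such that different blocks are more than $2h$ apart for small $\mu$.

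Replace the blocks by their resolutions, one after another. In each block put the outgoing $1$--fronts at $x^-$ and the outgoing $2$--fronts at $x^+$. By Lemma \ref{lem:interact}, this gives a pattern $\psi(0)\in\mathcal P$. Assign the cell $[x^--h,x^-]$ to each nonzero $1$--wave and the cell $[x^+,x^++h]$ to each nonzero $2$--wave. The cells do not overlap. Moving the fronts within their cells, in an order--preserving way, keeps the pattern in $\mathcal P$ and does not change the weights of its states. Put
\[
\tau_0=\frac h{4s_*},\qquad \tau_\mu=\min\{\tau_0,t'_\mu-t_\mu\}.
\]

\emph{Step 2: a comparison function.} For $0\le\tau\le\tau_\mu$, apply Lemma \ref{lem:shock} or Lemma \ref{lem:rare} in each cell, with time measured from $t_\mu$ and position measured outward from the block. The parameter $\kappa$ is chosen in Step 4.

In a rarefaction cell, let $\bar a$ be the common weight of the states. In a shock cell, let $\bar a$ be the geometric mean of the two weights. By \eqref{jumps}, these are $\bar ay_l$ on the side of the block and $\bar ay_r$ on the other side. Define
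\[
\mathcal G(\tau)=\sum_{\rm cells}\bar aF(\tau)+\int_{\text{outside the cells}}a_{\psi(0)}\,\eta(W(t_\mu+\tau)|\psi(0))\dd x
\]
and
\[
R(\tau)=\sum_{\text{shock cells}}\bar a\,(F-E_*)(\tau)\ge0 .
\]
We apply \eqref{entropy} on each interval outside the cells. The weighted fluxes at the ends of the cells cancel in pairs, and the fluxes vanish at $\pm\infty$. Since the strengths add up to at most $M$, the two lemmas give
\begin{equation}
\mathcal G(\tau)\le\mathcal G(0)+C(\kappa^2+\delta)\tau+C_*\int_0^\tau R+o(1).
\label{G1}
\end{equation}

\emph{Step 3: the initial value.} By the same lemmas, $\mathcal G(0)\le\mathcal J(\psi',t_\mu)+o(1)$, where $\psi'$ arises from $\psi(0)$ by moving each front outward by at most $\mu^{1/4}$. Let $\Omega$ be the union of the intervals $[x^--\mu^{1/4},x^++\mu^{1/4}]$. Then $|\Omega|=o(1)$, and $\psi'=\psi_\mu$ outside $\Omega$.

Write $a',\tilde v'$ for the weight and the volume of $\psi'$, and $a,\tilde v$ for those of $\psi_\mu$. We have
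\begin{equation}
a'\le a,\qquad a'/\tilde v'\le a/\tilde v\qquad\text{a.e. on }\R .
\label{order}
\end{equation}
On $[x^-,x^+]$ this follows from Lemma \ref{lem:interact}(2), and outside $\Omega$ from Lemma \ref{lem:interact}(1). On the rest of $\Omega$ it follows from Lemma \ref{lem:interact}(1) and \eqref{jumps}, because $a'$ and $a'/\tilde v'$ do not increase as one passes from an end state toward the middle state.

Now observe that
\[
a\,\eta(W|U)=a\Big(\frac{b^2}2-\log v\Big)+\frac a{\tilde v}\,v+O(1+|b|).
\]
By \eqref{order} and \eqref{growth},
\[
\mathcal J(\psi',t_\mu)-\mathcal J(\psi_\mu,t_\mu)\le C\int_\Omega\big(1+|b|+(\log v)^+\big)\dd x
\le C|\Omega|+C\sqrt{|\Omega|\,\mathcal J(\psi_\mu,t_\mu)} .
\]
Therefore
\begin{equation}
\mathcal G(0)\le\mathcal J(\psi_\mu,t_\mu)+o(1).
\label{G0}
\end{equation}
This holds even if the relative entropy concentrates in $\Omega$.

\emph{Step 4: a competitor at time $t=t_\mu+\tau$.} In each shock cell, place the shock at a point $X$ that attains $E_*(\tau)$. In each rarefaction cell, choose $X$ with $E(X,\tau)\le F(\tau)$. This defines a pattern $\psi^\tau\in\mathcal P$. As $\bar a\ge1$,
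\begin{equation}
\mathcal J(\psi^\tau,t)+\kappa\sum_{\text{shock cells}}\varphi(\sigma)|X-s\tau|\le\mathcal G(\tau)-R(\tau).
\label{G2}
\end{equation}
Let $\psi(\tau)$ be as in Lemma \ref{lem:track}. By that lemma, \eqref{metric}, and the nonexpansiveness of $S_\tau$,
\begin{align}
\dist(\psi^\tau,\bar U(t))
&\le\dist(\psi^\tau,\psi(\tau))+\dist(\psi(\tau),S_\tau\psi(0))+\dist(\psi(0),\psi_\mu)+\dist(\psi_\mu,\bar U(t_\mu))\notag\\
&\le C_1\sum_{\text{shock cells}}\varphi(\sigma)|X-s\tau|+C\delta\tau+\dist(\psi_\mu,\bar U(t_\mu))+o(1).
\label{G3}
\end{align}
The constant $C_1\ge1$ depends only on $M$ and $U_\pm$. Take $\varepsilon_0=1/C_1$ and $\kappa=C_1\varepsilon$. Add $\varepsilon$ times \eqref{G3} to \eqref{G2}, and use \eqref{G1}, \eqref{G0} and \eqref{nearmin}. We arrive at
\begin{equation}
\mathcal E^\mu(t_\mu+\tau)+R(\tau)\le\mathcal E^\mu(t_\mu)+\Gamma\tau+C_*\int_0^\tau R+o(1),
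\qquad\Gamma=C_0(\varepsilon^2+\delta).
\label{G4}
\end{equation}
This determines $C_0$. It depends only on $M$ and $U_\pm$, and not on $h$, $H$ or $N_*$.

\emph{Step 5: conclusion.} By \eqref{contra} and \eqref{G4}, $R(\tau)\le C_*\int_0^\tau R+o(1)$. Gronwall's inequality gives $R=o(1)$ on $[0,\tau_\mu]$. Returning to \eqref{G4}, we obtain
\[
\mathcal E^\mu(t_\mu+\tau_\mu)-2\Gamma(t_\mu+\tau_\mu)\le\ell-\Gamma\tau_\mu+o(1).
\]
If $\tau_\mu=\tau_0$, the right side is smaller than $\ell$ for small $\mu$, while the left side is at least $\ell$. Otherwise the left side equals $\ell'>\ell$, while the right side is at most $\ell+o(1)$. Both cases are impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Given $\delta\in(0,1]$, choose a step function in $\mathcal D$ with finitely many jumps, with total variation at most $M$, and within $\delta$ of $\bar U_0$ in $L^1$. Resolve each jump, keeping the fronts at the point of the jump. By \eqref{RPbound}, this gives a pattern $\psi_0$ with $\mathcal V(\psi_0)\le M$. Choose $N_*$ so large that $\psi_0\in\mathcal P$. By \eqref{triangle} and \eqref{metric},
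\[
\limsup_{\mu\to0}\mathcal E^\mu(0)\le C(\mathcal E_0+\delta).
\]
The same inequalities give, for every $\psi\in\mathcal P$,
\[
\int\eta(W^\mu(t)|\bar U(t))\dd x\le C\mathcal J(\psi,t)+C\,\dist(\psi,\bar U(t)).
\]
Hence this integral is at most $C\mathcal E^\mu(t)/\varepsilon$. By Proposition \ref{prop:main}, the left side of \eqref{main} is at most
\[
\frac C\varepsilon\big(\mathcal E_0+\delta+(\varepsilon^2+\delta)T\big).
\]
Let $\delta\to0$. If $\mathcal E_0>0$, take $\varepsilon=\min\{\varepsilon_0,\sqrt{\mathcal E_0/T}\}$. If $\mathcal E_0=0$, let $\varepsilon\to0$. This proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By \eqref{prep} we have $\mathcal E_0=0$, so the left side of \eqref{main} vanishes. This gives the convergence of $b^\mu$. It also gives that of $v^\mu$, since $|v^\mu-\bar v|\le C(\eta+\sqrt\eta)$ with $\eta=\eta(W^\mu|\bar U)$. The convergence of $u^\mu$ then follows from \eqref{ub} below.

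The mollification of $\bar U_0$ at scale $\mu$ satisfies \eqref{reg} and takes values in a fixed compact set of states. Its difference from $\bar U_0$ tends to zero in $L^2$. Finally,
\[
\mu^2\|\partial_xv_0^\mu\|_{L^2}^2\le\mu^2\|\partial_xv_0^\mu\|_{L^1}\|\partial_xv_0^\mu\|_{L^\infty}\le C\mu,
\]
so \eqref{prep} holds.
\end{proof}

\appendix
\section{Global existence and the physical velocity}\label{app}
We recall the classical estimates behind Proposition \ref{prop:exist}, following \cite{Ka,MV}, and keep track of their dependence on $\mu$. In this appendix $C$ may also depend on $(\hat v,\hat u)$.

\subsection{An energy estimate uniform in the viscosity}
Local existence and uniqueness in $H^1$ are standard. The solution continues as long as its $H^1$ norm and $\sup(1/v)$ stay bounded. Define the Eulerian position $Y$ by $Y_x=v$, $Y_t=u$ and $Y(0,0)=0$. Put $\tilde u=\hat u(Y)$, $\hat p=1/\hat v$, and
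\[
Z(t)=\int\Big\{\eta\big((v,u)\big|(\hat v,\tilde u)\big)+\eta\big((v,b)\big|(\hat v,\tilde u)\big)\Big\}\dd x .
\]
From \eqref{NS} and \eqref{b}, integration by parts gives
\[
Z'+\mu\int\Big(\frac{u_x^2}v+\frac{p_x^2}p\Big)\dd x
=\int\Big\{\hat u'(Y)\big[\mu u_x-2(1-\hat pv)-(u+b-2\tilde u)u\big]-2(u-\tilde u)\hat p_x\Big\}\dd x .
\]
The factor $\hat u'(Y)$ is supported in $I=\{x:|Y|\le1\}$, and $\int_Iv\dd x=2$. The relative entropy is bounded below where $v$ is small, so $|I|\le C(1+Z)$. The right side is therefore at most $\frac\mu2\int u_x^2/v\dd x+C(1+Z)$. By Gronwall's inequality,
\begin{equation}
Z(t)+\mu\int_0^t\!\!\int\Big(\frac{u_x^2}v+\frac{p_x^2}p\Big)\dd x\dd\tau\le Ce^{Ct}\big(1+Z(0)\big).
\label{Z}
\end{equation}

\subsection{Continuation}
Fix $\mu$ and a bounded time interval. Since $\mu(\log v)_x=u-b$, estimate \eqref{Z} bounds $\|(\log v)_x\|_{L^2}$. It also bounds the measure of the set where $|\log(v/\hat v)|>1$. Hence $\log v$ is bounded. Multiplying the momentum equation by $u_{xx}$ and using $\|u_x\|_{L^\infty}^2\le2\|u_x\|_{L^2}\|u_{xx}\|_{L^2}$, we obtain
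\[
\frac{\mathrm d}{\mathrm dt}\|u_x\|_{L^2}^2+c_\mu\|u_{xx}\|_{L^2}^2\le C_\mu\big(1+\|u_x\|_{L^2}^2\big).
\]
Thus $u$ is bounded, and $I$ stays in a bounded set. The $H^1$ norm of $(v-\hat v,u-\hat u)$ is then bounded, so the solution is global. By \eqref{b}, $\mu b_t=p(u-b)$. The functions $p$, $u$ and $b(\cdot,0)$ are continuous, and hence so is $b$. This proves Proposition \ref{prop:exist}.

\subsection{Comparison of the two velocities}
Assume \eqref{prep}. At $t=0$ the function $Y$ has the sign of $x$, so $\tilde u$ differs from the velocity of $U_\infty$ only on $I$. The bound for $|I|$ above uses only the volume part of the relative entropy. Hence $Z(0)$ is bounded as $\mu\to0$. For every bounded interval $J$, \eqref{b} and \eqref{Z} now give
\begin{equation}
\int_0^T\Big(\int_J|u-b|\dd x\Big)^2\dd t
\le\mu\Big(\sup_{t\le T}\int_Jv\dd x\Big)\int_0^T\!\!\int\mu\frac{p_x^2}p\dd x\dd t=O(\mu).
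\label{ub}
\end{equation}

\end{document}
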